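\documentclass[12pt, reqno]{amsart}
\usepackage[all]{xy}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\go}{G^{(0)}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\let\phi\varphi
\numberwithin{equation}{section}

\begin{document}

\title[Independence of the Haar system]
{Independence of the Haar system for $C^*$-algebras of locally compact groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46L55, 46L08, 22A22}

\begin{abstract}
Let $\lambda$ and $\mu$ be Haar systems on a second countable locally
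compact groupoid $G$. We show that $C^*(G,\lambda)$ and $C^*(G,\mu)$,
which have been known since 1987 to be Morita equivalent, are isomorphic.
The isomorphism is canonical up to an inner automorphism and passes to
the reduced algebras. The groupoid need not be Hausdorff, and when it is,
the result extends to Fell bundles. The proof uses a calculus of
equivalence bimodules to build operators between the Hilbert modules
attached to different Haar systems.
\end{abstract}

\maketitle

%======================================================================
\section{Introduction}

Convolution requires a choice of invariant measure. On a locally compact
group the choice is harmless, because any two Haar measures are
proportional. When Renault extended the construction of the group
$C^*$-algebra to locally compact groupoids \cite{ren-book}, he replaced
the Haar measure by a \emph{Haar system} $\lambda=\{\lambda^u\}$, and Haar
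systems are far from unique. On the pair groupoid $[0,1]\times[0,1]$, for
example, there is one for each Radon measure of full support on $[0,1]$,
so that two of them may well be mutually singular. Renault's algebras
$C^*(G,\lambda)$ and $C_r^*(G,\lambda)$ are therefore attached, in the
first instance, to the pair $(G,\lambda)$.

The equivalence theorem of Muhly, Renault and Williams
\cite[Theorem~2.8]{mrw} limits the dependence on $\lambda$. If $G$ is
second countable and $\mu$ is another Haar system, then $C_c(G)$ completes
to a $C^*(G,\mu)$--$C^*(G,\lambda)$ imprimitivity bimodule, which we call
$X(\mu,\lambda)$. Hence the two algebras are stably isomorphic \cite{bgr}.
The equivalence theorem has since been extended to non-Hausdorff groupoids
\cite{ren-87,mw-ren}, to Fell bundles \cite{mw-fell}, and to their reduced
algebras \cite{sw}. All of these results leave open the question of
whether $C^*(G,\mu)$ and $C^*(G,\lambda)$ are \emph{isomorphic}.

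The answer is known to be yes in some special cases. If
$\mu^u=(h\circ s)\lambda^u$ for a continuous function
$h\colon\go\to(0,\infty)$, then
\begin{equation}\label{eq-density}
f\mapsto (h\circ r)^{1/2}\,f\,(h\circ s)^{1/2}
\end{equation}
is an isomorphism of the convolution algebras. This takes care of \'etale
groupoids, of group bundles, and of smooth Haar systems on Lie groupoids.
For transitive groupoids one can appeal to the structure theorem
\cite[Theorem~3.1]{mrw}. The general question is the subject of Buneci's
paper \cite{bun} (see also the survey \cite{bun-survey}). She treats
locally transitive groupoids, and for groupoids with proper orbit space she
proves an independence theorem for a differently defined algebra
$M^*_\sigma(G,\lambda)$. As far as we know, the question has remained open
in general.

One would like more than an abstract isomorphism. Say that an isomorphism
$\Phi\colon A\to B$ \emph{implements} an $A$--$B$ imprimitivity bimodule
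$X$ if there is a unitary $U\colon X\to B$ of Hilbert $B$-modules such that
\begin{equation}\label{eq-implements}
U(a\cdot x)=\Phi(a)U(x)\quad\text{for $a\in A$ and $x\in X$.}
\end{equation}
The map \eqref{eq-density} implements $X(\mu,\lambda)$, it respects
regular representations, and it can be carried out in stages. We will
prove that there is always an isomorphism with these three properties.

\begin{thm}\label{main-thm}
Let $\lambda$ and $\mu$ be Haar systems on a second countable, locally
compact, not necessarily Hausdorff groupoid $G$.
\begin{enumerate}
\item There is an isomorphism $\Phi\colon C^*(G,\mu)\to C^*(G,\lambda)$
which implements $X(\mu,\lambda)$. The isomorphisms with this property are
exactly the maps $\Ad w\circ\Phi$, where $w$ is a unitary multiplier of
$C^*(G,\lambda)$.
\item For each such $\Phi$ there is an isomorphism $\Phi_r$ which makes the
diagram
\[
\xymatrix{
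C^*(G,\mu)\ar[rr]^{\Phi}_{\cong}\ar[d]&&C^*(G,\lambda)\ar[d]\\
C_r^*(G,\mu)\ar[rr]^{\Phi_r}_{\cong}&&C_r^*(G,\lambda)
}
\]
commute, where the vertical arrows are the quotient maps.
\item If $\nu$ is a third Haar system and $\Psi$ implements $X(\nu,\mu)$,
then $\Phi\circ\Psi$ implements $X(\nu,\lambda)$.
\end{enumerate}
When $G$ is Hausdorff, the same statements hold for the full and reduced
$C^*$-algebras of every separable saturated Fell bundle over $G$.
\end{thm}

The last sentence covers twisted groupoid $C^*$-algebras and groupoid
crossed products. The theorem is false without second countability
(Example~\ref{ex-big}). There is also no hope of a formula like
\eqref{eq-density}: even when $\frac12\lambda\le\mu\le\frac32\lambda$,
there need be no isomorphism which commutes with multiplication by
functions on $\go$ (Example~\ref{ex-osc}).

Our method comes from the proof of induction in stages for maximal
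coactions by an Huef, Kaliszewski, Raeburn and Williams \cite{hkrw}. Their
main tool is a calculus \cite[Theorem~3.1]{hkrw} in which the tensor product
of two bimodules built from spaces $P$ and $Q$ is identified with the
bimodule built from a quotient $P\mathbin{\#}Q$ of the fibred product. We
apply this idea with $P=Q=G$. Then $P\mathbin{\#}Q$ is again $G$, and all
that the calculus records is a change of measure:
\[
X(\nu,\mu)\otimes_{C^*(G,\mu)}X(\mu,\lambda)\cong X(\nu,\lambda).
\]
Composition formulas for groupoid bimodules are known in many settings
\cite{mrcun,landsman,tu,holkar}, and we claim no novelty for this one,
which we prove in Section~\ref{calculus}. The short Section~\ref{reg}
contains its counterpart for regular representations.

What is new is the way the formula is used. The heart of
Theorem~\ref{main-thm} is that $X(\mu,\lambda)$ and $X(\lambda,\lambda)$
are isomorphic as right Hilbert modules. Both are completions of $C_c(G)$,
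but the identity map need not even be closable (Example~\ref{ex-sing}), so
we cannot take its polar decomposition. The calculus, however, turns every
$e\in C_c(G)$ into an adjointable operator from either module to the other.
As $e$ runs through a suitable approximate identity, these operators
converge pointwise on $C_c(G)$ to the identity map, although their norms
may tend to infinity. We show that such approximations, in both
directions, force two countably generated Hilbert modules to be isomorphic.
This criterion (Theorem~\ref{thm-criterion}) is applied in
Section~\ref{isos} and proved in Section~\ref{crit-proof}. In
Section~\ref{main-proof} we assemble the proof of Theorem~\ref{main-thm}
and draw some consequences. The criterion has nothing to do with second
countability, and in Section~\ref{another} we use it to see how much of the
theorem survives for arbitrary locally compact Hausdorff groupoids.

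\subsection*{Notation and conventions}

We refer to \cite{lance} for Hilbert modules; $\LL(X,Y)$ denotes the
adjointable operators from $X$ to $Y$, and $\KK(X)$ the compact operators
on $X$.

A topological groupoid is \emph{locally compact} if its unit space $\go$
is Hausdorff and each point has a compact Hausdorff neighbourhood. We write
$G^u=r^{-1}(u)$ and $G_u=s^{-1}(u)$. As usual, $C_c(G)$ is the linear span
of the spaces $C_c(V)$, where $V\subseteq G$ is open and Hausdorff and
functions are extended by zero. A Haar system is a family of Radon
measures $\lambda^u$ with support $G^u$, such that
$x\lambda^{s(x)}=\lambda^{r(x)}$ for $x\in G$ and $u\mapsto\lambda^u(f)$ is
continuous for $f\in C_c(G)$. Products of compact subsets of $G$ are
compact, and $\sup_u\lambda^u(K)<\infty$ when $K$ is compact.

Until Section~\ref{another}, $G$ is second countable, and we treat two
cases simultaneously.
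\begin{enumerate}
\item[]\emph{The scalar case}: $G$ need not be Hausdorff, and
$\Gamma=C_c(G)$. We put $B_u=\mathbb C$ for $u\in\go$.
\item[]\emph{The bundle case}: $G$ is Hausdorff, $\BB=\{B_x\}_{x\in G}$ is a
separable, saturated, upper semicontinuous Fell bundle as in
\cite{mw-fell}, and $\Gamma$ is its space of continuous compactly supported
sections.
\end{enumerate}
In both cases, each Haar system $\lambda$ makes $\Gamma$ a $*$-algebra with
\[
(f*_\lambda g)(y)=\int_G f(x)g(x^{-1}y)\,d\lambda^{r(y)}(x)
\quad\text{and}\quad f^*(y)=f(y^{-1})^*.
\]
Neither $\Gamma$ nor the involution depends on $\lambda$. We abbreviate the
full and reduced completions to $C^*(\lambda)$ and $C_r^*(\lambda)$. They
are separable, and their norms are dominated by
\[
\|f\|_{I,\lambda}=\sup_{u\in\go}\max\Big\{\int_G\|f(x)\|\,d\lambda^u(x),\
\int_G\|f(x^{-1})\|\,d\lambda^u(x)\Big\}.
\]
We call a seminorm $N$ on $\Gamma$ \emph{locally bounded} if for each
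compact $K\subseteq G$ there is a constant $c_K$ such that
$N(f)\le c_K\|f\|_\infty$ whenever $f$ vanishes off $K$. Such seminorms are
continuous for the inductive limit topology.

%======================================================================
\section{A Calculus for Mixed-Convolution Bimodules}\label{calculus}

Left and right multiplication make $G$ into a $G$--$G$ equivalence, and
$\BB$ into a $\BB$--$\BB$ equivalence. Give the left copy of $G$ the Haar
system $\mu$ and the right copy the Haar system $\lambda$. For these data,
the equivalence theorem says that the operations
\begin{equation}\label{eq-X}
\begin{aligned}
a\cdot f&=a*_\mu f, &\qquad {}_*\langle f,g\rangle&=f*_\lambda g^*,\\
f\cdot b&=f*_\lambda b, & \langle f,g\rangle_*&=f^**_\mu g
\end{aligned}
\qquad(a,b,f,g\in\Gamma)
\end{equation}
make $\Gamma$ into a pre-imprimitivity bimodule, whose completion
$X(\mu,\lambda)$ is a $C^*(\mu)$--$C^*(\lambda)$ imprimitivity bimodule.
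In the scalar case this is \cite[Theorem~2.8]{mrw} for Hausdorff $G$, and
is due to Renault \cite{ren-87} in general (see
\cite[Theorem~5.5]{mw-ren}). In the bundle case it is
\cite[Theorem~6.4]{mw-fell}. Note that $X(\lambda,\lambda)$ is
$C^*(\lambda)$, viewed as a bimodule over itself.

The fibred product of two copies of this equivalence is the space of
composable pairs, on which the middle groupoid acts by
$(x,y)\cdot t=(xt,t^{-1}y)$. Multiplication identifies the orbit space
$G\mathbin{\#}G$ with $G$. The isomorphism in \cite[Theorem~3.1]{hkrw} is
obtained by integrating along the orbits of the middle group. If our middle
groupoid carries the Haar system $\mu$, the corresponding integral is
\[
\int_G f(xt)g(t^{-1}y)\,d\mu^{s(x)}(t)=(f*_\mu g)(xy).
\]

\begin{thm}\label{thm-calc}
Suppose that $\lambda$, $\mu$ and $\nu$ are Haar systems on $G$. Then
$f\otimes g\mapsto f*_\mu g$ extends to an isomorphism
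\[
\Omega\colon X(\nu,\mu)\otimes_{C^*(\mu)}X(\mu,\lambda)\to X(\nu,\lambda)
\]
of $C^*(\nu)$--$C^*(\lambda)$ imprimitivity bimodules.
\end{thm}

The proof needs two lemmas, both of which will be used again later.

\begin{lem}\label{lem-mixed}
Suppose that $\lambda$ and $\mu$ are Haar systems on $G$.
\begin{enumerate}
\item For $f,g,h\in\Gamma$ we have
$(f*_\mu g)*_\lambda h=f*_\mu(g*_\lambda h)$.
\item The norm of $X(\mu,\lambda)$ is locally bounded on $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Fubini's theorem and the invariance of $\lambda$,
\begin{align*}
\big((f*_\mu g)*_\lambda h\big)(z)
&=\int_G\int_G f(x)g(x^{-1}y)h(y^{-1}z)\,d\lambda^{r(z)}(y)\,d\mu^{r(z)}(x)\\
&=\int_G f(x)\int_G g(y)h(y^{-1}x^{-1}z)\,d\lambda^{s(x)}(y)\,d\mu^{r(z)}(x)\\
&=\big(f*_\mu(g*_\lambda h)\big)(z).
\end{align*}

(2) Suppose that $f$ vanishes off a compact set $K$. Then $f^**_\mu f$
vanishes off the symmetric compact set $K^{-1}K$, and is bounded by
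$\|f\|_\infty^2\sup_u\mu^u(K^{-1})$. Therefore
\[
\|f\|^2_{X(\mu,\lambda)}\le\|f^**_\mu f\|_{I,\lambda}
\le\|f\|_\infty^2\,\sup_u\mu^u(K^{-1})\,\sup_u\lambda^u(K^{-1}K).\qedhere
\]
\end{proof}

In view of part~(1), we omit brackets from products involving several Haar
systems.

\begin{lem}\label{lem-ai}
Suppose that $\lambda$ is a Haar system, $N$ is a locally bounded seminorm
on $\Gamma$, $f_1,\dots,f_n\in\Gamma$ and $\epsilon>0$. Then there exists
$e\in\Gamma$ such that $N(e*_\lambda f_j-f_j)<\epsilon$ for $1\le j\le n$.
\end{lem}

\begin{proof}
In the bundle case, $(\Gamma,*_\lambda)$ has a left approximate identity
for the inductive limit topology by \cite[Proposition~6.10]{mw-fell}, and
the lemma follows. The scalar case is also well known. We give the argument
because in Section~\ref{another} we need to know that it does not use
second countability.

We may assume that $f_j\in C_c(V_j)$ for some open Hausdorff set $V_j$. Let
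$K_j\subseteq V_j$ be its support, let $C=\bigcup_jr(K_j)$, and fix a
compact neighbourhood $M$ of $C$ in $G$. Let $\delta>0$. Consider the set of
pairs $(x,y)\in G\times V_j$ which either are not composable, or satisfy
$xy\in V_j$ and $|f_j(xy)-f_j(y)|<\delta$. This set is open and contains
$\go\times K_j$. Since $K_j$ is compact, it contains $W\times K_j$ for some
open $W\supseteq\go$, which we may take to be symmetric and independent of
$j$. Then
\begin{equation}\label{eq-unif}
|f_j(xy)-f_j(y)|<\delta\quad\text{for all $x\in W$ and $y\in G^{s(x)}$.}
\end{equation}
Indeed, if $y\in K_j$ we use the pair $(x,y)$; if $xy\in K_j$ we use the
pair $(x^{-1},xy)$; and otherwise both terms vanish.

Let $e_0\in C_c(G)$ be a finite sum of nonnegative bump functions which
vanishes off $W\cap M$ and is positive on $C$. The function
$h(u)=\lambda^u(e_0)$ is continuous, and there is $c>0$ such that $h\ge c$
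on $C$. Put $e=e_0/\max(c,h\circ r)$. Then $\lambda^u(e)\le1$ for all $u$,
with equality for $u\in C$. Thus $f_j(y)=\lambda^{r(y)}(e)f_j(y)$ for every
$y\in G$, and \eqref{eq-unif} gives
\[
|(e*_\lambda f_j)(y)-f_j(y)|
\le\int_G e(x)\,|f_j(x^{-1}y)-f_j(y)|\,d\lambda^{r(y)}(x)\le\delta.
\]
The function $e*_\lambda f_j-f_j$ vanishes off the compact set $MK_j$,
which does not depend on $\delta$. So it suffices to take $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-calc}]
For $f,f',g,g'\in\Gamma$, \eqref{eq-X} and Lemma~\ref{lem-mixed}(1) give
\begin{align*}
\langle f\otimes g,f'\otimes g'\rangle_*
&=\big\langle g,\langle f,f'\rangle_*\cdot g'\big\rangle_*
=g^**_\mu f^**_\nu f'*_\mu g'\\
&=(f*_\mu g)^**_\nu(f'*_\mu g'),
\end{align*}
which is the inner product of $f*_\mu g$ and $f'*_\mu g'$ in
$X(\nu,\lambda)$. So $\Omega$ is well defined and preserves the right inner
products. It preserves both actions by Lemma~\ref{lem-mixed}(1). Its range
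is closed, and is dense by Lemmas~\ref{lem-mixed}(2) and~\ref{lem-ai}. The
left inner product of an imprimitivity bimodule is determined by the rest
of the structure, so $\Omega$ preserves that too.
\end{proof}

Fixing the first variable in $\Omega$ gives the operators on which the
whole paper depends.

\begin{cor}\label{cor-ops}
Suppose that $\lambda$, $\mu$ and $\nu$ are Haar systems on $G$, and that
$e\in\Gamma$. Then $f\mapsto e*_\mu f$ extends to an adjointable operator
from $X(\mu,\lambda)$ to $X(\nu,\lambda)$.
\end{cor}

\begin{proof}
The map is $f\mapsto\Omega(e\otimes f)$, and hence has norm at most
$\|e\|_{X(\nu,\mu)}$. In the same way, $g\mapsto e^**_\nu g$ is bounded from
$X(\nu,\lambda)$ to $X(\mu,\lambda)$. The two maps are adjoint to each other
because $(e*_\mu f)^**_\nu g=f^**_\mu(e^**_\nu g)$.
\end{proof}

%======================================================================
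\section{Regularity}\label{reg}

Let $u\in\go$ and let $\omega$ be a state of $B_u$. We write
$\HH_\omega(\lambda)$ for the Hausdorff completion of $\Gamma$ with respect
to
\[
(f\mid g)=\omega\big((g^**_\lambda f)(u)\big).
\]
The \emph{regular representation} $R^\lambda_\omega$ of $C^*(\lambda)$ on
$\HH_\omega(\lambda)$ is given by $R^\lambda_\omega(a)f=a*_\lambda f$. It is
induced from the GNS representation of $\omega$. These GNS representations
together separate the points of the $C^*$-algebra of sections over $\go$,
so the reduced norm is $\sup_{u,\omega}\|R^\lambda_\omega(\cdot)\|$ (compare
\cite[\S4]{sw}). In the scalar case we recover the usual representation
$R_u^\lambda$ on $L^2(G_u,\lambda_u)$, where $\lambda_u$ is the image of
$\lambda^u$ under inversion.

That $X(\mu,\lambda)$ is compatible with the reduced norms is known
\cite{sw,tu}. We need it in the following form.

\begin{prop}\label{prop-reg}
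Suppose that $\lambda$ and $\mu$ are Haar systems on $G$. Then the
representation of $C^*(\mu)$ on
$X(\mu,\lambda)\otimes_{C^*(\lambda)}\HH_\omega(\lambda)$ induced from
$R^\lambda_\omega$ is unitarily equivalent to $R^\mu_\omega$.
\end{prop}

\begin{proof}
For $f,f',g,g'\in\Gamma$ we have
\begin{align*}
(f\otimes g\mid f'\otimes g')
&=\big(R^\lambda_\omega(\langle f',f\rangle_*)g\bigm| g'\big)\\
&=\omega\big(\big((f'*_\lambda g')^**_\mu(f*_\lambda g)\big)(u)\big).
\end{align*}
So $f\otimes g\mapsto f*_\lambda g$ extends to an isometry into
$\HH_\omega(\mu)$. It intertwines the actions of $C^*(\mu)$ by
Lemma~\ref{lem-mixed}(1). The seminorm of $\HH_\omega(\mu)$ is locally
bounded, so the isometry is onto by Lemma~\ref{lem-ai}.
\end{proof}

%======================================================================
\section{Hilbert Module Isomorphisms}\label{isos}

In this section we forget the left action on $X(\mu,\lambda)$, and show
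that what remains does not depend on $\mu$.

\begin{thm}\label{thm-free}
Suppose that $\lambda$ and $\mu$ are Haar systems on $G$. Then
$X(\mu,\lambda)$ is unitarily isomorphic to $C^*(\lambda)$ as a right
Hilbert $C^*(\lambda)$-module.
\end{thm}

We deduce this from a general criterion. Recall that a sequence $\{x_n\}$
\emph{generates} a Hilbert $B$-module $X$ if the elements $x_n\cdot b$ with
$b\in B$ span a dense subspace of $X$.

\begin{thm}\label{thm-criterion}
Suppose that $X$ and $Y$ are Hilbert modules over a $C^*$-algebra $B$,
generated by sequences $\{x_n\}$ and $\{y_n\}$, respectively. Suppose also
that there are sequences $\{S_k\}$ in $\LL(X,Y)$ and $\{T_k\}$ in
$\LL(Y,X)$ such that
\begin{equation}\label{eq-approx}
\lim_{k\to\infty}S_kx_n=y_n\quad\text{and}\quad
\lim_{k\to\infty}T_ky_n=x_n\quad\text{for every $n$.}
\end{equation}
Then there is a unitary in $\LL(X,Y)$.
\end{thm}

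No bound on $\|S_k\|$ or $\|T_k\|$ is assumed, and the unitary will not in
general carry $x_n$ to $y_n$. We postpone the proof of
Theorem~\ref{thm-criterion} to Section~\ref{crit-proof}.

\begin{proof}[Proof of Theorem~\ref{thm-free}]
Let $B=C^*(\lambda)$, $X=X(\mu,\lambda)$ and $Y=X(\lambda,\lambda)=B$. A
Hilbert module is countably generated if and only if its algebra of compact
operators is $\sigma$-unital \cite[Proposition~6.7]{lance}. Since
$\KK(X)\cong C^*(\mu)$ and $\KK(Y)\cong C^*(\lambda)$, both $X$ and $Y$ are
countably generated. Approximate each generator of each module by a
sequence from $\Gamma$, and list all the terms of these sequences. This
gives a single sequence $\{f_n\}$ in $\Gamma$ which generates both $X$ and
$Y$. We let $x_n$ and $y_n$ be the images of $f_n$ in $X$ and $Y$.

The seminorm $N=\|\cdot\|_X+\|\cdot\|_Y$ on $\Gamma$ is locally bounded by
Lemma~\ref{lem-mixed}(2). Applying Lemma~\ref{lem-ai}, once to $\mu$ and
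once to $\lambda$, we find $d_k,e_k\in\Gamma$ such that
\[
N(d_k*_\mu f_n-f_n)<\frac1k\quad\text{and}\quad
N(e_k*_\lambda f_n-f_n)<\frac1k\quad\text{for $n\le k$.}
\]
By Corollary~\ref{cor-ops}, there are adjointable operators
\begin{align*}
S_k&\colon X(\mu,\lambda)\to X(\lambda,\lambda)
&&\text{with $S_kf=d_k*_\mu f$, and}\\
T_k&\colon X(\lambda,\lambda)\to X(\mu,\lambda)
&&\text{with $T_kf=e_k*_\lambda f$}
\end{align*}
for $f\in\Gamma$. They satisfy \eqref{eq-approx}, so
Theorem~\ref{thm-criterion} gives the result.
\end{proof}

%======================================================================
\section{Proof of Theorem~\ref{thm-criterion}}\label{crit-proof}

We will identify both $X$ and $Y$ with one closed submodule of the standard
module $\ell^2(B)$. Two of the ingredients are familiar from the
Mingo--Phillips proof of Kasparov's stabilisation theorem \cite{mp}: we map
$\ell^2(B)$ into a module using rapidly decreasing multiples of the
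generators, and then take a polar decomposition (compare
\cite[Proposition~3.8]{lance}). The additional point is that the weights
can be chosen so that the pointwise convergence in \eqref{eq-approx} becomes
convergence in operator norm.

\subsection{Choosing the weights}
Convergent sequences are bounded, so for each $n\ge1$ the number
\[
M_n=1+\|x_n\|+\|y_n\|+\sup_k\|S_kx_n\|+\sup_k\|T_ky_n\|
\]
is finite. Put $c_n=2^{-n}M_n^{-1}$.

Suppose that $z=\{z_n\}$ is a sequence in a Hilbert $B$-module $Z$ such that
$\sum_nc_n\|z_n\|<\infty$. The map $(b_m)_m\mapsto z_n\cdot b_n$ from
$\ell^2(B)$ to $Z$ has norm at most $\|z_n\|$. It is adjointable: its
adjoint sends $w\in Z$ to the sequence with $\langle z_n,w\rangle$ in the
$n$th place and zeros elsewhere. Hence
\[
D_z\big((b_m)_m\big)=\sum_nc_n\,z_n\cdot b_n
\]
is a norm-convergent sum of adjointable operators, and
\begin{equation}\label{eq-D}
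D_z\in\LL(\ell^2(B),Z)\quad\text{with}\quad\|D_z\|\le\sum_nc_n\|z_n\|.
\end{equation}
Let $P=D_{\{x_n\}}\in\LL(\ell^2(B),X)$ and
$Q=D_{\{y_n\}}\in\LL(\ell^2(B),Y)$. The range of $P$ contains every
$x_n\cdot b$, and so is dense in $X$. Likewise $Q$ has dense range in $Y$.

\subsection{The adjoints have the same closed range}
Since $S_k$ is bounded and $B$-linear, $S_kP-Q=D_z$ for
$z_n=S_kx_n-y_n$. Thus \eqref{eq-D} gives
\[
\|S_kP-Q\|\le\sum_nc_n\|S_kx_n-y_n\|.
\]
The $n$th term on the right is at most $2^{-n}$ for every $k$, and tends to
$0$ as $k\to\infty$. So $S_kP\to Q$ in norm. Taking adjoints,
\[
Q^*y=\lim_{k\to\infty}P^*(S_k^*y)\in\overline{P^*X}
\quad\text{for all $y\in Y$.}
\]
In the same way $T_kQ\to P$ in norm, and $P^*x\in\overline{Q^*Y}$ for all
$x\in X$. Therefore
\begin{equation}\label{eq-F}
F:=\overline{P^*X}=\overline{Q^*Y}.
\end{equation}
This is a closed submodule of $\ell^2(B)$; we do not need it to be
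complemented.

\subsection{Polar decomposition}
Let $|P|=(P^*P)^{1/2}\in\LL(\ell^2(B))$. Since $P$ has dense range,
$F=\overline{P^*P\,\ell^2(B)}$. Now $P^*P=|P|^2$, and $|P|$ is a norm limit
of polynomials in $P^*P$ with no constant term, so
$F=\overline{|P|\,\ell^2(B)}$. For $\xi,\eta\in\ell^2(B)$ we have
\[
\langle |P|\xi,|P|\eta\rangle=\langle\xi,P^*P\eta\rangle
=\langle P\xi,P\eta\rangle.
\]
Hence $|P|\xi\mapsto P\xi$ is well defined, and extends to a $B$-linear map
$V_P\colon F\to X$ which preserves inner products. Its range is closed and
dense, so $V_P$ is bijective, and its inverse is an adjoint for it. Thus
$V_P$ is unitary.

By \eqref{eq-F}, the same construction applied to $Q$ gives a unitary
$V_Q\colon F\to Y$. Then $V_QV_P^*$ is a unitary from $X$ onto $Y$, and
Theorem~\ref{thm-criterion} is proved.\qed

\begin{rem}
In the situation of Theorem~\ref{thm-free}, $P^*P$ and $Q^*Q$ are the Gram
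matrices
\[
\big[c_mc_n\,f_m^**_\mu f_n\big]_{m,n}\quad\text{and}\quad
\big[c_mc_n\,f_m^**_\lambda f_n\big]_{m,n}
\]
in $C^*(\lambda)\otimes\KK(\ell^2)$. The argument shows that they generate
the same hereditary subalgebra $\KK(F)$, and that this subalgebra is a copy
of both $C^*(\mu)$ and $C^*(\lambda)$.
\end{rem}

%======================================================================
\section{Change of Haar System}\label{main-proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
The proof is the same in the scalar and bundle cases. Write
$B=C^*(\lambda)$ and $X=X(\mu,\lambda)$.

(1) Theorem~\ref{thm-free} provides a unitary $U\colon X\to B$. The left
action identifies $C^*(\mu)$ with $\KK(X)$, and left multiplication
identifies $B$ with $\KK(B)$. So $\Phi(a)=UaU^*$ defines an isomorphism of
$C^*(\mu)$ onto $B$ which satisfies \eqref{eq-implements}. Conversely,
\eqref{eq-implements} determines $\Phi$ in terms of $U$. The unitaries from
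$X$ to $B$ are the operators $wU$ with $w$ a unitary in $\LL(B)=M(B)$, and
$wU$ gives rise to $\Ad w\circ\Phi$.

(2) Let $\omega$ be a state of some $B_u$. The map
$x\otimes\xi\mapsto R^\lambda_\omega(Ux)\xi$ is a unitary from
$X\otimes_B\HH_\omega(\lambda)$ onto $\HH_\omega(\lambda)$, and by
\eqref{eq-implements} it carries the induced representation to
$R^\lambda_\omega\circ\Phi$. By Proposition~\ref{prop-reg},
$R^\lambda_\omega\circ\Phi$ is therefore equivalent to $R^\mu_\omega$. This
holds for all $u$ and $\omega$, so $\Phi$ is isometric for the reduced
seminorms, and induces the required $\Phi_r$.

(3) Let $V\colon X(\nu,\mu)\to C^*(\mu)$ be a unitary associated with
$\Psi$. Then $y\otimes x\mapsto U(V(y)\cdot x)=\Phi(V(y))U(x)$ defines a
unitary from $X(\nu,\mu)\otimes_{C^*(\mu)}X$ onto $B$. It carries the action
of $a\in C^*(\nu)$ to left multiplication by $\Phi(\Psi(a))$. Composing it
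with the inverse of the isomorphism $\Omega$ of Theorem~\ref{thm-calc}
shows that $\Phi\circ\Psi$ implements $X(\nu,\lambda)$.
\end{proof}

\begin{rem}\label{rem-inverse}
If $\Phi$ implements $X(\mu,\lambda)$, then $\Phi^{-1}$ implements
$X(\lambda,\mu)$. Indeed, let $\Psi$ implement $X(\lambda,\mu)$. Both
$\Phi\circ\Psi$ and the identity implement $X(\lambda,\lambda)$, so
$\Phi\circ\Psi=\Ad w$ for some unitary multiplier $w$. Hence
$\Phi^{-1}=\Ad\Psi(w^*)\circ\Psi$.
\end{rem}

\subsection{What the isomorphism preserves}
Let $O\subseteq\go$ be open and invariant, and let $\Gamma_O$ consist of the
elements of $\Gamma$ which vanish off some compact subset of $r^{-1}(O)$.
This is an ideal for every convolution product, and we write $I_O(\lambda)$
for its closure in $C^*(\lambda)$. For $\phi\in C_b(\go)$, let $M_\phi$ be
the usual multiplier, given on $\Gamma$ by $M_\phi f=(\phi\circ r)f$. It is
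central when $\phi\circ r=\phi\circ s$.

\begin{cor}\label{cor-ideals}
Suppose that $\Phi$ implements $X(\mu,\lambda)$. Then
$\Phi(I_O(\mu))=I_O(\lambda)$ for every open invariant $O\subseteq\go$, and
$\Phi(M_\phi a)=M_\phi\Phi(a)$ whenever $a\in C^*(\mu)$ and
$\phi\circ r=\phi\circ s$.
\end{cor}

\begin{proof}
For $a,f,g\in\Gamma$, \eqref{eq-implements} gives
\begin{equation}\label{eq-sandwich}
U(f)^*\Phi(a)U(g)=\langle f,a\cdot g\rangle_*=f^**_\mu a*_\mu g.
\end{equation}
If $a\in\Gamma_O$, the right-hand side lies in $\Gamma_O$. Since
$U(\Gamma)$ is dense in $C^*(\lambda)$, it follows that
$\Phi(a)\in I_O(\lambda)$. Thus $\Phi(I_O(\mu))\subseteq I_O(\lambda)$, and
Remark~\ref{rem-inverse} gives the reverse inclusion. If
$\phi\circ r=\phi\circ s$, then replacing $a$ by $M_\phi a$ multiplies the
right-hand side of \eqref{eq-sandwich} by $M_\phi$. So
$U(f)^*\big(\Phi(M_\phi a)-M_\phi\Phi(a)\big)U(g)=0$ for all $f$ and $g$,
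and the second assertion follows.
\end{proof}

For the rest of this section we stay in the scalar case. We write $\Out A$
for the quotient of $\Aut A$ by the automorphisms $\Ad w$ coming from
unitary multipliers.

\begin{cor}\label{cor-functor}
Let $G$ and $H$ be second countable locally compact groupoids with Haar
systems $\mu$ and $\lambda$. If $G$ and $H$ are isomorphic as topological
groupoids, then $C^*(G,\mu)\cong C^*(H,\lambda)$ and
$C_r^*(G,\mu)\cong C_r^*(H,\lambda)$. Moreover, there is a canonical
homomorphism from the group of all topological automorphisms of $H$ into
$\Out C^*(H,\lambda)$.
\end{cor}

\begin{proof}
An isomorphism $\theta\colon G\to H$ carries $\mu$ to a Haar system
$\theta\mu$, and $\theta_*f=f\circ\theta^{-1}$ identifies the full and
reduced algebras of $(G,\mu)$ with those of $(H,\theta\mu)$. So the first
assertion follows from Theorem~\ref{main-thm}.

For $\theta\in\Aut H$, choose $\Phi_\theta$ implementing
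$X(\theta\lambda,\lambda)$. The class of $\Phi_\theta\circ\theta_*$ in
$\Out C^*(H,\lambda)$ does not depend on the choice. If also
$\eta\in\Aut H$, then $\Psi=\theta_*\circ\Phi_\eta\circ\theta_*^{-1}$
implements $X(\theta\eta\lambda,\theta\lambda)$, and
\[
(\Phi_\theta\circ\theta_*)\circ(\Phi_\eta\circ\eta_*)
=(\Phi_\theta\circ\Psi)\circ(\theta\eta)_*.
\]
By Theorem~\ref{main-thm}(3), $\Phi_\theta\circ\Psi$ is a possible choice
for $\Phi_{\theta\eta}$.
\end{proof}

For instance, for a second countable locally compact transformation group
$(K,Y)$, the crossed products $C_0(Y)\rtimes K$ and $C_0(Y)\rtimes_rK$
depend, up to isomorphism, only on the topological groupoid $K\ltimes Y$.

A continuous field with isomorphic fibres need not be even locally trivial
\cite{dd}, so the next statement says more than that each
$C^*(G,\lambda_t)$ is isomorphic to $C^*(G,\lambda)$.

\begin{cor}\label{cor-family}
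Suppose that $G$ is Hausdorff and has a Haar system $\lambda$. Let $T$ be a
second countable locally compact Hausdorff space, and let
$\{\lambda_t\}_{t\in T}$ be Haar systems on $G$ such that
$(t,u)\mapsto\lambda_t^u(f)$ is continuous for all $f\in C_c(G)$. Give
$T\times G$ the Haar system $\mu^{(t,u)}=\delta_t\times\lambda_t^u$. Then
$C^*(T\times G,\mu)$ is $C_0(T)$-linearly isomorphic to
$C_0(T,C^*(G,\lambda))$.
\end{cor}

\begin{proof}
The second algebra is the $C^*$-algebra of $T\times G$ for the Haar system
$\delta_t\times\lambda^u$. Functions of $t$ alone are invariant, so
Theorem~\ref{main-thm} and Corollary~\ref{cor-ideals} apply.
\end{proof}

We also obtain a substitute for the uniqueness of Haar measure which does
not mention $C^*(G,\lambda)$. For Hausdorff $G$, let $L^2(G,\lambda)$ be the
Hilbert $C_0(\go)$-module obtained by completing $C_c(G)$ with respect to
$\langle f,g\rangle=(f^**_\lambda g)|_{\go}$. Its fibre at $u$ is
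$L^2(G_u,\lambda_u)$. The algebra $C^*(G,\lambda)$ acts on it through the
representations $R_u^\lambda$, and $G$ acts through the unitaries
\[
\rho_x\colon L^2(G_{s(x)},\lambda_{s(x)})\to L^2(G_{r(x)},\lambda_{r(x)}),
\qquad(\rho_x\xi)(y)=\xi(yx).
\]

\begin{cor}\label{cor-L2}
Suppose that $G$ is Hausdorff, with Haar systems $\lambda$ and $\mu$. Then
there is a unitary $V\colon L^2(G,\mu)\to L^2(G,\lambda)$ such that
$V_{r(x)}\rho_x=\rho_xV_{s(x)}$ for all $x\in G$.
\end{cor}

\begin{proof}
As in the proof of Proposition~\ref{prop-reg}, the map
$f\otimes g\mapsto f*_\lambda g$ identifies
$X(\mu,\lambda)\otimes_{C^*(\lambda)}L^2(G,\lambda)$ with $L^2(G,\mu)$. So
if $U$ is as in the proof of Theorem~\ref{main-thm}, there is a unitary $V$
such that $V(f*_\lambda g)=U(f)\cdot g$. On the fibres,
\[
V_u(f*_\lambda\xi)=R_u^\lambda(Uf)\xi
\quad\text{for $f\in C_c(G)$ and $\xi\in C_c(G_u)$.}
\]
Right translation commutes with left convolution, so for
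$\xi\in C_c(G_{s(x)})$ we have
\[
V_{r(x)}\rho_x(f*_\lambda\xi)=R^\lambda_{r(x)}(Uf)\rho_x\xi
=\rho_xR^\lambda_{s(x)}(Uf)\xi=\rho_xV_{s(x)}(f*_\lambda\xi).
\]
The vectors $f*_\lambda\xi$ span a dense subspace of
$L^2(G_{s(x)},\mu_{s(x)})$, and the result follows.
\end{proof}

\subsection{What it cannot preserve}\label{sec-pair}
Let $m$ be a Radon probability measure with full support on a compact
Hausdorff space $Z$. The pair groupoid $Z\times Z$ has the Haar system
$\lambda_m^y=\delta_y\times m$. The dense subalgebra $C(Z)\odot C(Z)$ of the
convolution algebra is a directed union of matrix algebras, one for each
finite-dimensional subspace of $C(Z)\subseteq L^2(Z,m)$. It follows that
the full and reduced algebras are both $\KK(L^2(Z,m))$, and $M_\phi$ is the
operator of multiplication by $\phi$.

\begin{ex}\label{ex-sing}
Take $Z=[0,1]$. Let $m$ be Lebesgue measure, let $m'$ be a purely atomic
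probability measure with full support, and put $\lambda=\lambda_m$ and
$\mu=\lambda_{m'}$. The operators $M_\phi$ have common eigenvectors in
$L^2(m')$ but not in $L^2(m)$. Isomorphisms between algebras of compact
operators are spatial, so no isomorphism of $C^*(\mu)$ onto $C^*(\lambda)$
carries the subalgebra $\{M_\phi\}$ of one multiplier algebra onto that of
the other.

Since $m$ and $m'$ are mutually singular, there are $\phi_k\in C(Z)$ which
tend to $0$ in $L^2(m')$ and to $1$ in $L^2(m)$. By \eqref{eq-X}, the
functions $\phi_k\circ r$ tend to $0$ in $X(\mu,\lambda)$ and to the constant
function $1$ in $X(\lambda,\lambda)$. Thus the identity map of $C_c(G)$ is
not closable as an operator between these modules.
\end{ex}

Absolute continuity does not remove the difficulty.

\begin{ex}\label{ex-osc}
Let $T=\{1,2,\dots,\infty\}$ be the one-point compactification of the
positive integers, and let $G=T\times([0,1]\times[0,1])$. Let $m_\infty$ be
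Lebesgue measure, and let $dm_n(y)=(1+\frac12\sin2\pi ny)\,dy$ for finite
$n$. By the Riemann--Lebesgue lemma,
\[
\lambda^{(n,y)}=\delta_n\times\delta_y\times m_\infty\quad\text{and}\quad
\mu^{(n,y)}=\delta_n\times\delta_y\times m_n
\]
are both Haar systems, and $\frac12\lambda\le\mu\le\frac32\lambda$. We claim
that no isomorphism $\Phi$ of $C^*(\mu)$ onto
$C^*(\lambda)=C(T,\KK(L^2[0,1]))$ satisfies $\Phi(M_\phi a)=M_\phi\Phi(a)$
for all $a$ and all $\phi\in C(\go)$.

Suppose that $\Phi$ does. The constant function $1$ on $G$ is a projection
$p\in C^*(\mu)$, and $\Phi(p)$ is a norm-continuous family of projections
$q_n$. Multiplying $p$ by the indicator function of $\{n\}\times[0,1]$ shows
that $q_n\ne0$ for finite $n$, and hence $q_\infty\neq0$ too. For
$\phi\in C[0,1]$ we have $pM_\phi p=M_\psi p$, where
$\psi(n,y)=m_n(\phi)$. So $q_nM_\phi q_n=m_n(\phi)q_n$, and
$m_n(\phi)=\|q_nM_\phi q_n\|$ when $\phi\ge0$. Taking
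$\phi(y)=1+\sin2\pi ny$ gives
\[
\tfrac14=m_n(\phi)-m_\infty(\phi)
\le\|q_nM_\phi q_n-q_\infty M_\phi q_\infty\|\le4\|q_n-q_\infty\|
\]
for every finite $n$. This contradicts $q_n\to q_\infty$.
\end{ex}

%======================================================================
\section{Another Application of Theorem~\ref{thm-criterion}}\label{another}

We now drop second countability. Deitmar used pair groupoids of large
compact spaces to show that Haar systems need not exist \cite{deitmar}.
Groupoids of the same kind show that Theorem~\ref{main-thm} needs some
countability hypothesis.

\begin{ex}\label{ex-big}
The compact space $Z=\{0,1\}^{\mathbb R}$ has a countable dense subset, by
the Hewitt--Marczewski--Pondiczery theorem. So it carries a purely atomic
probability measure $m$ with full support, and $L^2(Z,m)$ is separable. The
Haar measure $m'$ of the compact group $Z$ also has full support, but
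$L^2(Z,m')$ is not separable, because $Z$ has uncountably many characters.
By the discussion at the start of Section~\ref{sec-pair}, the full and
reduced algebras of $Z\times Z$ are separable for $\lambda_m$, and are not
even $\sigma$-unital for $\lambda_{m'}$.
\end{ex}

When one of the two reduced algebras is $\sigma$-unital, this is the only
thing that can go wrong.

\begin{prop}\label{prop-sigma}
Let $\lambda$ and $\mu$ be Haar systems on an arbitrary locally compact
Hausdorff groupoid $G$, and suppose that $C_r^*(G,\lambda)$ is
$\sigma$-unital. Then $C_r^*(G,\mu)$ is isomorphic to $C_r^*(G,\lambda)$ if
and only if it is $\sigma$-unital.
\end{prop}

\begin{proof}
Necessity is clear, so suppose that both algebras are $\sigma$-unital. Put
$\lambda_1=\lambda$ and $\lambda_2=\mu$. Let $L$ be the product of $G$ with
the pair groupoid on $\{1,2\}$, equipped with the Haar system
\[
\kappa^{(u,i)}=\lambda_1^u\times\delta_{(i,1)}+\lambda_2^u\times\delta_{(i,2)};
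\]
this is the linking groupoid of the identity equivalence (see
\cite[\S2]{sw}). Then $C_c(L)$ consists of the $2\times2$ matrices over
$C_c(G)$, with
\[
(FF')_{ik}=\sum_jF_{ij}*_{\lambda_j}F'_{jk}\quad\text{and}\quad
(F^*)_{ij}=(F_{ji})^*.
\]
Let $D_{ij}$ be the closure in $C_r^*(L,\kappa)$ of the matrices supported
in the $(i,j)$ entry. Each $D_{ij}$ is a completion of $C_c(G)$ in a norm
which is dominated by the $I$-norm of $L$, and hence is locally bounded.

The regular representation of $L$ at a unit $(u,k)$ acts on
$L^2(G_u,\lambda_u)\oplus L^2(G_u,\mu_u)$. Its restriction to the $(j,j)$
corner is $R_u^{\lambda_j}$ on the $j$th summand and zero on the other.
Thus $D_{jj}=C_r^*(G,\lambda_j)$. Multiplication in $C_r^*(L,\kappa)$ makes
$D_{21}$ a Hilbert $D_{22}$--$D_{11}$ bimodule, with operations given by
\eqref{eq-X}. The scalar case of Lemma~\ref{lem-ai} did not use second
countability, and it shows that both inner products are full. So
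$\KK(D_{21})\cong D_{22}$, and the Hilbert $D_{11}$-modules $X=D_{21}$ and
$Y=D_{11}$ are both countably generated.

For $d,e\in C_c(G)$, left multiplication by $d\in D_{12}$ and by
$e\in D_{21}$ gives adjointable operators $f\mapsto d*_\mu f$ from $X$ to
$Y$ and $f\mapsto e*_\lambda f$ from $Y$ to $X$. We can therefore choose
$f_n$, $d_k$ and $e_k$ exactly as in the proof of Theorem~\ref{thm-free},
and Theorem~\ref{thm-criterion} shows that $X$ and $Y$ are unitarily
isomorphic. Hence
\[
C_r^*(G,\mu)\cong\KK(X)\cong\KK(Y)\cong C_r^*(G,\lambda).\qedhere
\]
\end{proof}

%======================================================================
\begin{thebibliography}{99}

\bibitem{bgr} L. G. Brown, P. Green and M. A. Rieffel, \emph{Stable
isomorphism and strong Morita equivalence of $C^*$-algebras}, Pacific J.
Math. \textbf{71} (1977), 349--363.

\bibitem{bun} M. R. Buneci, \emph{Isomorphic groupoid $C^*$-algebras
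associated with different Haar systems}, New York J. Math. \textbf{11}
(2005), 225--245.

\bibitem{bun-survey} M. R. Buneci, \emph{Groupoid $C^*$-algebras}, Surv.
Math. Appl. \textbf{1} (2006), 71--98.

\bibitem{deitmar} A. Deitmar, \emph{On Haar systems for groupoids}, Z. Anal.
Anwend. \textbf{37} (2018), 269--275.

\bibitem{dd} J. Dixmier and A. Douady, \emph{Champs continus d'espaces
hilbertiens et de $C^*$-alg\`ebres}, Bull. Soc. Math. France \textbf{91}
(1963), 227--284.

\bibitem{holkar} R. D. Holkar, \emph{Composition of topological
correspondences}, J. Operator Theory \textbf{78} (2017), 89--117.

\bibitem{hkrw} A. an Huef, S. Kaliszewski, I. Raeburn and D. P. Williams,
\emph{Induction in stages for crossed products of $C^*$-algebras by maximal
coactions}, J. Funct. Anal. \textbf{252} (2007), 356--398.

\bibitem{lance} E. C. Lance, \emph{Hilbert $C^*$-modules: a toolkit for
operator algebraists}, London Math. Soc. Lecture Note Ser., vol.~210,
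Cambridge Univ. Press, 1995.

\bibitem{landsman} N. P. Landsman, \emph{Operator algebras and Poisson
manifolds associated to groupoids}, Comm. Math. Phys. \textbf{222} (2001),
97--116.

\bibitem{mp} J. A. Mingo and W. J. Phillips, \emph{Equivariant triviality
theorems for Hilbert $C^*$-modules}, Proc. Amer. Math. Soc. \textbf{91}
(1984), 225--230.

\bibitem{mrcun} J. Mr\v{c}un, \emph{Functoriality of the bimodule associated
to a Hilsum--Skandalis map}, $K$-Theory \textbf{18} (1999), 235--253.

\bibitem{mrw} P. S. Muhly, J. N. Renault and D. P. Williams,
\emph{Equivalence and isomorphism for groupoid $C^*$-algebras}, J. Operator
Theory \textbf{17} (1987), 3--22.

\bibitem{mw-fell} P. S. Muhly and D. P. Williams, \emph{Equivalence and
disintegration theorems for Fell bundles and their $C^*$-algebras},
Dissertationes Math. \textbf{456} (2008), 1--57.

\bibitem{mw-ren} P. S. Muhly and D. P. Williams, \emph{Renault's equivalence
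theorem for groupoid crossed products}, New York J. Math. Monographs,
vol.~3, 2008.

\bibitem{ren-book} J. Renault, \emph{A groupoid approach to
$C^*$-algebras}, Lecture Notes in Math., vol.~793, Springer, Berlin, 1980.

\bibitem{ren-87} J. Renault, \emph{Repr\'esentation des produits crois\'es
d'alg\`ebres de groupo\"{\i}des}, J. Operator Theory \textbf{18} (1987),
67--97.

\bibitem{sw} A. Sims and D. P. Williams, \emph{An equivalence theorem for
reduced Fell bundle $C^*$-algebras}, New York J. Math. \textbf{19} (2013),
159--178.

\bibitem{tu} J.-L. Tu, \emph{Non-Hausdorff groupoids, proper actions and
$K$-theory}, Doc. Math. \textbf{9} (2004), 565--597.

\end{thebibliography}

\end{document}
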